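\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Remark}[thm]{Remark}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{rem}{\begin{Remark}\rm}{\end{Remark}}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}%
 {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newenvironment{proofof}[1]{{\noindent\bf Proof of #1.}}%
 {\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
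\newcommand{\mto}{\mapsto}
\DeclareMathOperator{\Evol}{Evol}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\id}{id}
\begin{document}
\begin{center}
{\Large\bf Measurable controls on regular Lie groups}\vspace{4mm}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
We prove that every regular Lie group modelled on a sequentially
complete locally convex space is $L^1$-regular. For an arbitrary
regular Lie group, we approximate trajectories with controls in the
closed convex hull of a set~$S$ uniformly by trajectories with
staircase controls in~$S$, and we show that compact convex metrizable
control sets have compact reachable sets. Regularity cannot be
omitted: we construct a Fr\'echet-Lie group with a smooth exponential
function in which the bang-bang principle fails.
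\end{abstract}
{\bf Classification:} 22E65 (primary); 34A12, 34H05, 46E40, 93B03.

\section{Introduction and statement of main results}
Let $G$ be a Lie group modelled on a locally convex space, with neutral
element~$e$ and Lie algebra~$\cg$. A \emph{control} is an integrable
function $\gamma\colon[0,T]\to\cg$. The initial value problem
\[
\dot\eta(t)=\eta(t).\gamma(t),\qquad \eta(0)=e
\]
has at most one solution. If there is one, we call it the
\emph{evolution} $\Evol(\gamma)$ and put
$\evol(\gamma):=\Evol(\gamma)(T)$. The group is \emph{$C^k$-regular}
if all $C^k$-controls on $[0,1]$ have evolutions and
$\evol\colon C^k([0,1],\cg)\to G$ is smooth. For $k=\infty$ this is
Milnor's notion of a \emph{regular} Lie group~\cite{Mil}. If $\cg$ is
sequentially complete, $G$ is \emph{$L^p$-regular} if all
$L^p$-controls have evolutions and
$\Evol\colon L^p([0,1],\cg)\to C([0,1],G)$ is smooth
\cite{MeR,Nik}. The implications
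\begin{equation}\label{chain}
L^1\mbox{-regular}\;\Rightarrow\;L^p\mbox{-regular}\;\Rightarrow\;
C^0\mbox{-regular}\;\Rightarrow\;C^k\mbox{-regular}\;\Rightarrow\;
\mbox{regular}
\end{equation}
are known (see \cite{SEM,MeR,Nik}).

Gl\"ockner and Hilgert \cite[Theorem~1.4]{GH} studied right actions of
an $L^1$-regular group~$G$ on a manifold~$M$. Suppose that an open
subset of~$M$ can be reached from~$x_0$ in time~$T$ with a control
taking values in $S\sub\cg$. They showed that it can then be reached
with a staircase control in~$S$. If $S$ is convex and the convex hull
of its set $\ex(S)$ of extreme points is dense in~$S$, a staircase
control in $\ex(S)$ suffices (the \emph{bang-bang principle}). They
also gave variants for $L^q$-regular and $C^0$-regular groups
\cite[Theorems~1.10 and~9.1]{GH}.

We show that regularity in Milnor's sense is enough. The reason is
that the implications (\ref{chain}) can be reversed. Recall that $\cg$
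is \emph{integral complete} if continuous curves in~$\cg$ have
integrals in~$\cg$. Local $\mu$-convexity, a triangle inequality for
products in~$G$, is recalled in~\ref{chart}.

\begin{thm}\label{thmA}
Let $G$ be a regular Lie group modelled on a locally convex space.
\begin{itemize}
\item[\rm(a)] $G$ is locally $\mu$-convex and $C^1$-regular.
\item[\rm(b)] $G$ is $C^0$-regular if and only if $\cg$ is integral
complete.
\item[\rm(c)] If $\cg$ is sequentially complete, then $G$ is
$L^1$-regular.
\end{itemize}
\end{thm}
In particular, all conditions in (\ref{chain}) are equivalent for
Fr\'echet-Lie groups.

\begin{rem}
The closest earlier results are due to Hanusch. He proved that local
$\mu$-convexity is equivalent to continuity of $\evol$ in the
$C^0$-topology~\cite{Han}. He deduced it from regularity when $\cg$ is
an asymptotic estimate Lie algebra, a growth condition on iterated
brackets~\cite{AE}. As far as we know, $L^1$-regularity had only been
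established class by class: see \cite{MeR} for Banach-Lie groups and
diffeomorphism groups, and \cite{GS} for strong ILB-Lie groups.
Necessity in~(b) is \cite[Theorem~C]{SEM}. By~(a) and \cite{Tro}, every
regular Lie group has the strong Trotter property; compare
\cite[\S6.5]{GaN}, where this is recorded for $C^0$-regular groups.
\end{rem}

A \emph{staircase function} is constant on each open interval of some
finite partition of its domain. Our main result on control concerns
whole trajectories and arbitrary control sets.

\begin{thm}\label{thmB}
Let $G$ be a regular Lie group modelled on a locally convex space,
$S\sub\cg$ be non-empty and $T>0$. Let $\gamma\in\cL^1([0,T],\cg)$
take values in $\overline{\conv}(S)$ and have an evolution $($as it
does whenever $\cg$ is sequentially complete$)$. For each identity
neighbourhood $W\sub G$, there is a staircase function
$\beta\colon[0,T]\to S$ such that
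\[
\Evol(\beta)(t)\in W\Evol(\gamma)(t)\quad\mbox{for all $t\in[0,T]$.}
\]
The same can be achieved with a smooth function
$\beta\colon[0,T]\to\conv(S)$.
\end{thm}

\begin{cor}\label{corB}
Let a regular Lie group $G$ act continuously from the right on a
topological space~$M$. Let $x_0\in M$, $U\sub M$ be open, $S\sub\cg$ be
non-empty and $T>0$. If one of the following classes contains a control
$\gamma$ on $[0,T]$ with $x_0.\evol(\gamma)\in U$, then all of them do:
\begin{itemize}
\item[\rm(a)] $\cL^1$-functions with values in $\overline{\conv}(S)$
which have an evolution;
\item[\rm(b)] staircase functions with values in~$S$;
\item[\rm(c)] smooth functions with values in $\conv(S)$.
\end{itemize}
\end{cor}
Applied to $S$ and to $\ex(S)$, this gives all conclusions of
\cite[Theorems 1.4, 1.10 and~9.1]{GH} for every regular Lie group. For
compact control sets we obtain the following analogue of Filippov's
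theorem~\cite{Fil}. Metrizability is automatic if $\cg$ is a Fr\'echet
space.

\begin{thm}\label{thmC}
Let $G$ be a regular Lie group, $T>0$ and $S\sub\cg$ be non-empty,
compact, convex and metrizable. Then each measurable
$\gamma\colon[0,T]\to S$ has an evolution. These evolutions form a
compact subset of $C([0,T],G)$, in which the evolutions of
$\ex(S)$-valued staircase functions are dense. In particular, for a
continuous right $G$-action on a space~$M$, the set of points reachable
from $x_0\in M$ in time~$T$ is compact, and a closed set which can be
reached at all can be reached in minimal time.
\end{thm}

Staircase controls have evolutions as soon as $G$ has an exponential
function. One may therefore ask whether that is all the bang-bang
principle needs. It is not, even when $S$ is a line segment.

\begin{thm}\label{thmD}
There exist a Fr\'echet-Lie group $G$ with a smooth exponential
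function, $X,Y\in\cg$ and a neighbourhood $U$ of
$\exp\big(\frac12(X+Y)\big)$ such that $\evol(\beta)\notin U$ for every
staircase function $\beta\colon[0,1]\to\{X,Y\}$. In particular, the
Trotter product formula fails in~$G$, and $G$ is not regular.
\end{thm}

\begin{rem}
Milnor's question whether completeness of the modelling space forces
regularity (see \cite[Problem~II.2]{Nee}) was recently answered in the
negative by Han and Saluta~\cite{HS}. Their groups are modelled on
non-metrizable spaces. Theorem~\ref{thmD} gives a negative answer for
Fr\'echet spaces as well. As in~\cite{HS}, we use a group $1+A$ for an
algebra~$A$, and a semidirect product which turns time into a state
variable. Our algebra is different. It is in the spirit of
\.Zelazko's non-m-convex Fr\'echet algebra on which all entire
functions operate~\cite{Zel}.
\end{rem}

The key step is in Section~\ref{sec-prod}. Regularity controls products
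$g_1\cdots g_n$ when the sizes of the factors are $\ell^\theta$-summable
for some small $\theta>0$. A bisection argument of the kind used for
Young integrals and in the sewing lemma \cite{You,FPM} nearly
doubles~$\theta$, so that $\theta=1$ is reached in finitely many steps.
Sections~\ref{sec-cont} and~\ref{sec-ex} treat continuity and existence
of evolutions. Section~\ref{sec-reach} contains the applications to
control, and Section~\ref{sec-counter} the counterexample.

\section{Preliminaries and notation}
We use Keller's $C^k_c$-calculus, as in \cite{GaN,Nee}. Locally convex
spaces are Hausdorff, and ``seminorm'' means ``continuous seminorm''.

\begin{numba}\label{basic}
Let $\Omega$ be open in a locally convex space and $K\sub\Omega$ be
compact. Let $f\colon\Omega\times E_1\times\cdots\times E_k\to F$ be
continuous and $k$-linear in the last $k$ arguments. For each seminorm
$p$ on~$F$, there are seminorms $q,q_1,\ldots,q_k$ such that
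$z+w\in\Omega$ and
\[
p(f(z+w,v_1,\ldots,v_k))\leq q_1(v_1)\cdots q_k(v_k)
\]
whenever $z\in K$ and $q(w)\leq1$. This follows from continuity of $f$
at the points of $K\times\{0\}$, compactness and homogeneity.
\end{numba}

\begin{numba}\label{chart}
Fix a chart $\phi\colon U_\phi\to V_\phi\sub\cg$ of $G$ with $V_\phi$
convex, $\phi(e)=0$ and $d\phi|_\cg=\id$. Let $\psi:=\phi^{-1}$.
Seminorms on $\cg$ are tacitly taken so large that their closed unit
balls lie in~$V_\phi$. Put
\[
|g|_q:=q(\phi(g))\;\mbox{ if $g\in U_\phi$,}\qquad
|g|_q:=\infty\;\mbox{ otherwise.}
\]
The sets $\{g\colon|g|_q\leq1\}$ form a basis of identity
neighbourhoods. Following \cite{SEM}, $G$ is \emph{locally
$\mu$-convex} if for each $p$ there is $q$ such that
\begin{equation}\label{mu}
|g_1\cdots g_n|_p\leq\sum_{i=1}^n|g_i|_q
\quad\mbox{whenever the right-hand side is $\leq1$.}
\end{equation}
\end{numba}

\begin{numba}\label{est}
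Given a seminorm $p$ and a compact set $K\sub G$, the following
estimates hold for all sufficiently large seminorms~$q$. Here
$|g|_q,|h|_q\leq1$, $k\in K$, $v\in\cg$ and
$m:=\max\{q(x),q(y),q(z)\}\leq1$.
\begin{itemize}
\item[(E1)] $|g^{-1}|_p$, $p(\phi(gh)-\phi(h))$ and
$p(\phi(hg)-\phi(h))$ are at most $|g|_q$.
\item[(E2)] $|hgh^{-1}|_p$, $|h^{-1}gh|_p$ and $|kgk^{-1}|_p$ are at
most $|g|_q$.
\item[(E3)] $p(\Ad(k)v)$, $p(\Ad(h)v)$ and $p(d\phi(h.v))$ are at most
$q(v)$, and $p(\Ad(h)v-v)\leq|h|_q\,q(v)$.
\item[(E4)] $|\psi(y)\psi(z)|_p\leq m$ and
$|\psi(x+y+z)^{-1}\psi(x)\psi(y)\psi(z)|_p\leq m^2$.
\item[(E5)] $|\exp(x)\exp(y)\exp(-x-y)|_p\leq q(x)q(y)$, if $G$ has a
smooth exponential function (as regular Lie groups do).
\end{itemize}
To see this, apply \ref{basic} to the respective map, or to its first or
second derivative in the chart, and integrate along segments. The second
map in (E4) vanishes to second order at~$0$. The map in (E5) vanishes if
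$x=0$ or $y=0$.
\end{numba}

\begin{numba}\label{prim}
Let $\cL^1([a,b],E)$ be the space of Lusin measurable functions
$\gamma\colon[a,b]\to E$ with
$\|\gamma\|_{\cL^1,q}:=\int_a^bq(\gamma(t))\,dt<\infty$ for all
seminorms~$q$, as in \cite[\S10]{GH} and~\cite{Nik}. Every such $\gamma$
can be approximated in $\cL^1$ by staircase functions with values in
$\gamma([a,b])$; see \cite[Lemma~6.1 and \S10]{GH}.

A continuous map $y\colon[a,b]\to E$ is a \emph{primitive} of $\gamma$
if $y(t)-y(s)$ is the weak integral $\int_s^t\gamma$ for all $s<t$.
Primitives always exist if $E$ is sequentially complete~\cite{Nik}.
If $f$ is smooth on a neighbourhood of $y([a,b])$, then $f\circ y$ is a
primitive of $df(y,\gamma)$. To check this for arbitrary~$E$, we may
assume that $f$ is real-valued. By~\ref{basic} there is a seminorm $q$
with the following property. If $\ell:=\int_s^tq(\gamma)\leq1$, then
both $f(y(t))-f(y(s))$ and $\int_s^tdf(y,\gamma)$ differ from
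$df(y(s),y(t)-y(s))$ by at most~$\ell^2$. Now sum over fine partitions.
\end{numba}

\begin{numba}\label{logder}
For continuous $\eta\colon[a,b]\to G$ and $\gamma\in\cL^1([a,b],\cg)$,
write $\delta\eta=\gamma$ if $\varphi\circ\eta$ is a primitive of
$d\varphi(\eta.\gamma)$ on each subinterval which $\eta$ maps into the
domain of a chart~$\varphi$. If also $\eta(a)=e$, then
$\eta=\Evol(\gamma)$. For sequentially complete $\cg$ this is the
Carath\'eodory solution of~\cite{GH}; for continuous $\gamma$ it is the
classical solution. The chain rule in \ref{prim} gives
\begin{equation}\label{prodrule}
\delta(\eta\zeta)=\Ad(\zeta^{-1})\delta\eta+\delta\zeta,\qquad
\delta(\eta\zeta^{-1})=\Ad(\zeta)(\delta\eta-\delta\zeta).
\end{equation}
In particular, evolutions are unique. If $y$ is a $V_\phi$-valued
primitive of~$\gamma$, then $\delta(\psi\circ y)=\Theta(y,\gamma)$,
where $\Theta(x,v):=\psi(x)^{-1}.T\psi(x,v)$. The map $\Theta$ is
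smooth, linear in~$v$, and $\Theta(0,v)=v$.
\end{numba}

\begin{numba}\label{aver}
If $\gamma$ has a primitive and $\cP$ is a partition of $[a,b]$, let
$\gamma_\cP$ be the staircase function whose value on each interval of
$\cP$ is the mean value of~$\gamma$ there. Then
$\|\gamma_\cP\|_{\cL^1,q}\leq\|\gamma\|_{\cL^1,q}$ and
$\sup q(\gamma_\cP)\leq\sup q(\gamma)$ for all~$q$. Since staircase
functions are dense, $\gamma_\cP\to\gamma$ in $\cL^1$ as the mesh of
$\cP$ tends to~$0$.
\end{numba}

\section{Products of many small elements}\label{sec-prod}
In Sections~\ref{sec-prod} through~\ref{sec-reach}, $G$ is a regular Lie
group. We first prove that it is locally $\mu$-convex.

Let $W$ be an identity neighbourhood and $\theta\in\,]0,1]$. We say that
$P(W,\theta)$ \emph{holds} if there is a seminorm $q$ (a \emph{witness})
such that, for all $n\in\N$ and $g_1,\ldots,g_n\in G$,
\[
\sum_{i=1}^n|g_i|_q^\theta\leq1\quad\Longrightarrow\quad
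g_1\cdots g_n\in W.
\]

\begin{numba}\label{pulse}
As in \cite{Han}, we join group elements by paths which are constant
near their ends. Fix a smooth $\rho\colon[0,1]\to[0,1]$ which is $0$
near~$0$ and $1$ near~$1$. For $x\in V_\phi$, let
$c_x(s):=\psi(\rho(s)x)$, so that $\delta c_x=\rho'\,\Theta(\rho x,x)$.
Let $\|\cdot\|_{C^k,p}$ be the supremum of $p$ over the derivatives of
order $\leq k$. Given $k$ and~$p$, \ref{basic} provides $q$ such that
\[
\|\delta c_x\|_{C^k,p}\leq q(x)\quad\mbox{whenever $q(x)\leq1$.}
\]
If $c_x$ is traversed on an interval of length $\ell\leq1$, the bound
becomes $\ell^{-k-1}q(x)$.
\end{numba}

\begin{la}\label{start}
For each identity neighbourhood $W$, there is $\theta\in\,]0,1]$ such
that $P(W,\theta)$ holds.
\end{la}
\begin{proof}
Since $\evol$ is continuous at $0\in C^\infty([0,1],\cg)$, there are $k$
and $p$ such that $\evol(\gamma)\in W$ if
$\|\gamma\|_{C^k,p}\leq2^{k+1}$. Take $q$ as in~\ref{pulse} and
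$\theta:=1/(k+1)$. Let $g_i=\psi(x_i)$ with $\sum_iq(x_i)^\theta\leq1$.
Divide $[0,1]$ into $n$ intervals of positive lengths
$\ell_i\geq\frac12q(x_i)^\theta$. On the $i$th interval, traverse
$g_1\cdots g_{i-1}c_{x_i}$. This gives a smooth path $\eta$ from $e$ to
$g_1\cdots g_n$ with
$\|\delta\eta\|_{C^k,p}\leq\max_i\ell_i^{-k-1}q(x_i)\leq2^{k+1}$.
\end{proof}

\begin{la}\label{double}
If $P(W,\theta)$ holds, then $P(VW,\theta')$ holds for every identity
neighbourhood $V$ and every $\theta'\in\,]0,1]$ with $\theta'<2\theta$.
\end{la}
\begin{proof}
Let $p$ be a witness for $P(W,\theta)$. By (E2), there is $p_1$ such
that $|h^{-1}gh|_p\leq|g|_{p_1}$ if $|g|_{p_1},|h|_{p_1}\leq1$. By
Lemma~\ref{start}, there are $\sigma\in\,]0,1]$ and a witness $p_2$ for
$P(\{h\colon|h|_{p_1}\leq1\},\sigma)$. Choose $q$ such that (E4) holds
for both $p_1$ and~$p_2$, and $\psi(x)\in V$ if $q(x)\leq1$. Put
$\alpha:=1/\theta'\geq1$. As $2\alpha\theta>1$, there is $c\in\,]0,1]$
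with
\begin{equation}\label{choicec}
\sum_{j=0}^\infty(c\,2^{-\alpha j})^\sigma\leq1
\quad\mbox{and}\quad
\sum_{j=0}^\infty2^j(c^24^{-\alpha j})^\theta\leq1.
\end{equation}
We show that $q/c$ is a witness for $P(VW,\theta')$.

Let $g_i=\psi(x_i)$ for $i\in I_0:=\{1,\ldots,n\}$. For a set
$I\sub I_0$ of consecutive integers, put
\[
w(I):=\sum_{i\in I}(q(x_i)/c)^{\theta'},\qquad
x_I:=\sum_{i\in I}x_i,
\]
and assume $w(I_0)\leq1$. Since $\theta'\leq1$, we have
$q(x_I)\leq c\,w(I)^\alpha$. Define
\[
R_I:=\psi(x_I)^{-1}\prod_{i\in I}g_i,
\]
with the factors in increasing order. Thus $R_\emptyset=e$.

If $I\neq\emptyset$, let $i\in I$ be the largest index for which
$I':=\{l\in I\colon l<i\}$ satisfies $w(I')\leq w(I)/2$. Then also
$I'':=\{l\in I\colon l>i\}$ satisfies $w(I'')\leq w(I)/2$. Put
\[
a_I:=\psi(x_i)\psi(x_{I''}),\qquad
r_I:=\psi(x_I)^{-1}\psi(x_{I'})\psi(x_i)\psi(x_{I''}).
\]
The product over $I$ equals $\psi(x_{I'})R_{I'}\,a_IR_{I''}$, whence
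\begin{equation}\label{recur}
R_I=r_I\,(a_I^{-1}R_{I'}a_I)\,R_{I''}.
\end{equation}
Give $I_0$ level~$0$. If $I$ has level~$j$, give those of $I',I''$ which
are non-empty level $j+1$. This process stops, as each splitting removes
an index. There are at most $2^j$ sets $I$ of level~$j$. They satisfy
$w(I)\leq2^{-j}$ and hence, by (E4),
\[
|a_I|_{p_2}\leq c\,2^{-\alpha j},\qquad
|r_I|_{p_1}\leq c^24^{-\alpha j}.
\]
Iterating (\ref{recur}), we write $R_{I_0}$ as a product with one factor
$h_I^{-1}r_Ih_I$ for each set $I$ which received a level. Here $h_I$ is
a (possibly empty) product of elements $a_J$ with $J$ of \emph{pairwise
distinct levels}. The first inequality in (\ref{choicec}) therefore
gives $|h_I|_{p_1}\leq1$. Thus
$|h_I^{-1}r_Ih_I|_p\leq c^24^{-\alpha j}$ for $I$ of level~$j$, and the
second inequality gives $R_{I_0}\in W$. Hence
$g_1\cdots g_n=\psi(x_{I_0})R_{I_0}\in VW$.
\end{proof}

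\begin{prop}\label{isconvex}
$G$ is locally $\mu$-convex.
\end{prop}
\begin{proof}
Given an identity neighbourhood $W_0$, choose $W$ with $WW\sub W_0$ and
then $\theta$ as in Lemma~\ref{start}. Next choose $m\in\N$ with
$(3/2)^m\theta\geq1$ and an identity neighbourhood $V$ with
$V^m\sub W$. Applying Lemma~\ref{double} $m$ times, we get $P(V^mW,1)$
and thus $P(W_0,1)$.

Given $p$, take $q_1$ as in (E1) and a witness $q\geq q_1$ for
$P(\{h\colon|h|_{q_1}\leq1\},1)$. If $\sum_i|g_i|_q\leq1$, then all
partial products $h_i:=g_1\cdots g_i$ satisfy $|h_i|_{q_1}\leq1$. So
$p(\phi(h_i)-\phi(h_{i-1}))\leq|g_i|_q$, and summation gives~(\ref{mu}).
\end{proof}

\section{Continuity of evolution}\label{sec-cont}
Let $\cD$ be the set of all $\gamma\in\cL^1([0,T],\cg)$ which have an
evolution. It contains the smooth functions and the staircase functions.
The next lemma and Proposition~\ref{cont}\,(a) are known consequences of
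local $\mu$-convexity (cf.\ \cite[Lemma~14.9]{SEM}, \cite{Han} and
\cite[\S7]{GH}). We include the short proofs for our class of paths.

\begin{la}\label{L1est}
For each seminorm $p$, there is a seminorm $q$ such that
\[
|\eta(a)^{-1}\eta(b)|_p\leq\int_a^bq(\delta\eta(t))\,dt
\]
for all paths $\eta\colon[a,b]\to G$ for which $\delta\eta$ exists and
the right-hand side is $\leq1$.
\end{la}
\begin{proof}
Choose $p_1$ for $p$ as in~(\ref{mu}), and $q$ for $p_1$ as in~(E3).
Take a partition $(t_i)$ so fine that
$|\eta(t_{i-1})^{-1}\eta(t)|_q\leq1$ for $t\in[t_{i-1},t_i]$.
Integration in the chart $\phi$ gives
$|\eta(t_{i-1})^{-1}\eta(t_i)|_{p_1}\leq\int_{t_{i-1}}^{t_i}q(\delta\eta)$.
Now use~(\ref{mu}).
\end{proof}

\begin{la}\label{gauge}
For each seminorm $p$, there is a seminorm $q$ with the following
property. Let $\beta\in\cD$, $\gamma\in\cL^1([0,T],\cg)$ and $y$ be a
primitive of $\beta-\gamma$ with $\sup q(y)\leq1$. Then
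$\chi:=\Evol(\beta)(\psi\circ y)^{-1}$ satisfies
\[
\|\delta\chi-\gamma\|_{\cL^1,p}\leq
\sup q(y)\,\big(\|\beta\|_{\cL^1,q}+\|\gamma\|_{\cL^1,q}\big).
\]
\end{la}
\begin{proof}
By (\ref{prodrule}), $\delta\chi=f(y,\beta,\gamma)$ with
$f(x,u,v):=\Ad(\psi(x))(u-\Theta(x,u-v))$. This map is smooth, linear in
$(u,v)$, and $f(0,u,v)=v$. Applying \ref{basic} to its derivative
in~$x$, we find $q$ such that
$p(f(x,u,v)-v)\leq q(x)(q(u)+q(v))$ if $q(x)\leq1$.
\end{proof}

\begin{prop}\label{cont}
Let $\gamma\in\cD$ and $(\beta_i)$ be a net in~$\cD$. Then
$\Evol(\beta_i)\to\Evol(\gamma)$ in $C([0,T],G)$ in each of the
following cases:
\begin{itemize}
\item[\rm(a)] $\beta_i\to\gamma$ in $\cL^1$.
\item[\rm(b)] $(\beta_i)$ is bounded in $\cL^1$, and $\beta_i-\gamma$
has a primitive $y_i$ with $y_i(0)=0$ such that $y_i\to0$ uniformly.
\end{itemize}
\end{prop}
\begin{proof}
(a) With $\eta:=\Evol(\gamma)$, we have
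$\delta(\Evol(\beta_i)\eta^{-1})=\Ad(\eta)(\beta_i-\gamma)$. This tends
to $0$ in $\cL^1$ by (E3), as $\eta$ has compact image.
Lemma~\ref{L1est} applies.

(b) The path $\chi_i:=\Evol(\beta_i)(\psi\circ y_i)^{-1}$ is defined
eventually. It starts at~$e$, and $\delta\chi_i\to\gamma$ in $\cL^1$ by
Lemma~\ref{gauge}. So $\chi_i\to\Evol(\gamma)$ by~(a), while
$\psi\circ y_i\to e$ uniformly.
\end{proof}

\section{Existence of evolutions}\label{sec-ex}
We now prove Theorem~\ref{thmA}, taking $T=1$. The time for which
Lemma~\ref{L1est} applies depends on the seminorm, so a subdivision of
$[0,1]$ chosen in advance does not suffice. We use transfinitely many
time steps instead, and therefore need infinite products.

Call a sequence $(h_n)$ in $G$ \emph{summable} if, for each
seminorm~$p$, we have $\sum_{n\geq N}|h_n|_p<\infty$ for some~$N$. Call
it \emph{geometric} if $|h_n|_p=O(2^{-n})$ for each~$p$.

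\begin{la}\label{geom}
If $(h_n)$ is geometric, then $h_1\cdots h_n$ converges in~$G$.
\end{la}
\begin{proof}
Omitting finitely many terms, we may write $h_n=\psi(x_n)$. On the
interval $[1-\frac1n,1-\frac1{n+1}]$, let $\gamma$ be the logarithmic
derivative of $c_{x_n}$, traversed on this interval. By~\ref{pulse}, its
$k$th derivative there is $O(n^{2k+2}2^{-n})$ in each seminorm. So
$\gamma(1):=0$ extends $\gamma$ to a smooth function on $[0,1]$, and
$h_1\cdots h_n=\Evol(\gamma)(1-\frac1{n+1})\to\evol(\gamma)$.
\end{proof}

\begin{prop}\label{exist}
Let $\gamma\in\cL^1([0,1],\cg)$ have a primitive. Then $\gamma$ has an
evolution if one of the following conditions holds:
\begin{itemize}
\item[\rm(A)] $\gamma$ has bounded image.
\item[\rm(B)] $h_1\cdots h_n$ converges for each summable sequence
$(h_n)$ in~$G$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1. Let $\beta\in\cL^1([0,\tau],\cg)$, with bounded image in
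case {\rm(A)}. If $\beta$ has an evolution on $[0,t]$ for each $t<\tau$,
then it has one on $[0,\tau]$.}

The evolutions combine to a path $\zeta\colon[0,\tau[\,\to G$. Put
$t_n:=(1-2^{-n})\tau$. By Lemma~\ref{L1est}, the sequence
$h_n:=\zeta(t_{n-1})^{-1}\zeta(t_n)$ is summable, and it is geometric in
case~(A). Hence $\zeta(t_n)$ converges. By the same lemma,
$\zeta(t_n)^{-1}\zeta(t)\to e$ uniformly in $t\in[t_n,\tau[$. So $\zeta$
extends continuously to~$\tau$. In a chart around $\zeta(\tau)$, the
integral equation extends to $\tau$ by continuity.\medskip

\emph{Step 2. For each identity neighbourhood $W$, there are a
continuous path $\zeta\colon[0,1]\to G$ and a neighbourhood $\cN$ of
$\gamma$ in $\cL^1$ such that}
\begin{equation}\label{tube}
\Evol(\alpha)(t)\in W\zeta(t)\quad
\mbox{\emph{for all $\alpha\in\cN\cap\cD$ and $t\in[0,1]$.}}
\end{equation}

By Lemma~\ref{L1est}, there is $q$ such that every path $\chi$ with
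$\chi(0)=e$ and $\|\delta\chi\|_{\cL^1,q}\leq1$ stays in~$W$. Consider
all pairs $(\tau,\beta)$, where $\tau\in[0,1]$ and
$\beta\colon[0,\tau[\,\to\cg$ is Lusin measurable, such that:
\begin{itemize}
\item[(i)] $\int_0^\tau r(\beta)\leq\int_0^\tau r(\gamma)$ and
$\sup r(\beta)\leq\sup r(\gamma)$ for every seminorm~$r$;
\item[(ii)] $\beta$ has an evolution $\zeta$ on $[0,\tau]$;
\item[(iii)] $\int_0^\tau q(\Ad(\zeta)(\gamma-\beta))\leq\tau/2$.
\end{itemize}
The pair with $\tau=0$ qualifies. Order the pairs by extension. The
union of a chain satisfies~(i). It then satisfies (ii) by Step~1, and
(iii) by monotone convergence. By Zorn's Lemma there is a maximal pair
$(\tau,\beta)$.

Suppose that $\tau<1$. By (E3), there is $q_1$ with
$q(\Ad(\zeta(\tau)h)v)\leq q_1(v)$ whenever $|h|_{q_1}\leq1$. Choose
$q_2$ for $q_1$ as in Lemma~\ref{L1est}, and $\tau'\in\,]\tau,1]$ with
$\int_\tau^{\tau'}q_2(\gamma)\leq1$. By~\ref{aver}, there is a partition
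$\cP$ of $[\tau,\tau']$ with
$\int_\tau^{\tau'}q_1(\gamma-\gamma_\cP)\leq(\tau'-\tau)/2$. Extend
$\beta$ by $\gamma_\cP$. Then (i) and (ii) persist. So does~(iii),
because $|\zeta(\tau)^{-1}\zeta(t)|_{q_1}\leq1$ for $t\in[\tau,\tau']$.
This contradicts maximality. Thus $\tau=1$.

Let $\cN$ consist of all $\alpha$ with
$\|\Ad(\zeta)(\alpha-\gamma)\|_{\cL^1,q}\leq\frac12$. It is a
neighbourhood of $\gamma$, by~(E3). For $\alpha\in\cN\cap\cD$, we have
$\delta(\Evol(\alpha)\zeta^{-1})=\Ad(\zeta)(\alpha-\beta)$, and this has
$\|\cdot\|_{\cL^1,q}$-norm at most~$1$. So (\ref{tube}) holds.\medskip

\emph{Step 3. Fix $t\in[0,1]$. Let $\gamma_m^t:=\gamma_\cP$ for the
partition $\cP$ given by $t$ and the multiples of $2^{-m}$. Then
$g_m:=\Evol(\gamma_m^t)(t)$ converges in~$G$.}

Let $I$ range through the $2^m$ dyadic intervals of length $2^{-m}$, and
let $I',I''$ be the left and right halves of~$I$. Put
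\[
x_I:=\int_{I\cap[0,t]}\gamma,\qquad
r_I:=\exp(x_{I'})\exp(x_{I''})\exp(-x_I).
\]
Then $g_m=\prod_I\exp(x_I)$ and $g_{m+1}=\prod_Ir_I\exp(x_I)$. Hence
\[
g_{m+1}g_m^{-1}=\prod_Ik_Ir_Ik_I^{-1},
\]
where $k_I$, the product of the factors of $g_m$ to the left of~$I$, is
a value of $\Evol(\gamma_m^t)$.

Given $p$, choose $p_1$ as in~(\ref{mu}) and $p_2$ for $p_1$ as in~(E2).
Apply Step~2 with $W:=\{h\colon|h|_{p_2}\leq1\}$. For large $m$ we have
$\gamma_m^t\in\cN$ and thus $k_I\in WK$, with $K:=\zeta([0,1])$ compact.
Using (E2) for $K$ and then (E5), we find $q$ such that
\[
|k_Ir_Ik_I^{-1}|_{p_1}\leq w(I')w(I''),\quad\mbox{where }\,
w(J):=\int_Jq(\gamma),
\]
for all large $m$ and all~$I$. Let $\ve_m:=\sum_Iw(I')w(I'')$. The
rectangles $I'\times I''$, taken over all $m$ and~$I$, have disjoint
interiors. Therefore $\sum_m\ve_m\leq w([0,1])^2$. In case~(A), we even
have $\ve_m=O(2^{-m})$. By~(\ref{mu}),
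$|g_{m+1}g_m^{-1}|_p\leq\ve_m$ for large~$m$.

In view of (E1), the sequence $h_m:=g_mg_{m+1}^{-1}$ is summable, and it
is geometric in case~(A). So $h_1\cdots h_{m-1}=g_1g_m^{-1}$ converges,
and so does~$g_m$.\medskip

\emph{Step 4.} Let $\eta(t)$ be the limit from Step~3. If $W$ is closed,
(\ref{tube}) gives $\eta(t)\in W\zeta(t)$ for all~$t$. Hence
$\Evol(\alpha)(t)\eta(t)^{-1}\in WW^{-1}$ for all $t$ and all
$\alpha\in\cN\cap\cD$. It follows that $\eta_m:=\Evol(\gamma_m^1)$
converges uniformly to~$\eta$, which is therefore continuous.

Suppose that $\eta$ maps $[a,b]$ into the domain of a chart~$\varphi$.
Then so does $\eta_m$ for large~$m$. By~\ref{basic},
$d\varphi(\eta_m.\gamma_m^1)\to d\varphi(\eta.\gamma)$ in $\cL^1$ on
$[a,b]$. Passing to the limit in the integral equation, we obtain
$\delta\eta=\gamma$.
\end{proof}

\begin{la}\label{summ}
If $\cg$ is sequentially complete, then condition {\rm(B)} holds.
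\end{la}
\begin{proof}
Let $(h_n)$ be summable; we may assume $h_n=\psi(x_n)$. For
$0\leq m\leq n$, consider the pointwise product
$u_{m,n}:=c_{x_{m+1}}\cdots c_{x_n}$ of the paths from~\ref{pulse}. By
(\ref{mu}) and (E1), $u_{m,n}(s)^{-1}\to e$ as $m\to\infty$, uniformly
in $n\geq m$ and $s\in[0,1]$. By (E3) and~\ref{pulse}, also
\[
\delta u_{m,n}=\sum_{k=m+1}^n\Ad(u_{k,n}^{-1})\,\delta c_{x_k}\to0
\]
with the same uniformity. The functions $\beta_n:=\delta u_{0,n}$ satisfy
\[
\beta_n=\Ad(u_{m,n}^{-1})\beta_m+\delta u_{m,n}.
\]
Let $p$ be given, and $q$ be as in~(E3). For a fixed large~$m$, the
formula shows that $p(\beta_n)\leq q(\beta_m)+1$ for all $n\geq m$. So
$(\beta_n)$ is bounded in $C([0,1],\cg)$. For large $m$ and $n\geq m$,
it also shows that
\[
p(\beta_n-\beta_m)\leq|u_{m,n}^{-1}|_q\,q(\beta_m)+p(\delta u_{m,n}).
\]
Thus $(\beta_n)$ is a Cauchy sequence. Its limit $\beta$ is continuous
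and has an evolution, by case~(A) of Proposition~\ref{exist}. Hence
$h_1\cdots h_n=\evol(\beta_n)\to\evol(\beta)$, by
Proposition~\ref{cont}\,(a).
\end{proof}

\begin{proofof}{Theorem~\ref{thmA}}
(a) and (b). Local $\mu$-convexity is Proposition~\ref{isconvex}. We use
the following result of \cite{Han} and \cite[Theorem~E]{SEM}. Suppose
that all $C^k$-controls have evolutions and that $\evol$ is continuous
on $C^k([0,1],\cg)$. Then $G$ is $C^k$-regular, provided that $\cg$ is
Mackey complete (if $k\geq1$) or integral complete (if $k=0$).

As $G$ is regular, $\cg$ is Mackey complete
\cite[Remark~II.5.3]{Nee}, whence $C^1$-curves have primitives. If $\cg$
is integral complete, so do continuous curves. In both cases, evolutions
exist by Proposition~\ref{exist}, and $\evol$ is continuous by
Proposition~\ref{cont}\,(a). Necessity in~(b) is \cite[Theorem~C]{SEM}.

(c) By Proposition~\ref{exist} and Lemma~\ref{summ}, the map
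$\Evol\colon L^1([0,1],\cg)\to H:=C([0,1],G)$ is everywhere defined. It
is continuous by Proposition~\ref{cont}\,(a).

Given $\gamma,\beta\in\cL^1([0,1],\cg)$, put $\eta:=\Evol(\gamma)$,
$\alpha:=\Ad(\eta)\beta$ and $y(t):=\int_0^t\alpha$. By (\ref{prodrule}),
$\Evol(\gamma+s\beta)=\Evol(s\alpha)\eta$ for $s\in\R$. By
Lemmas~\ref{gauge} and~\ref{L1est},
$\Evol(s\alpha)=\chi_s\,(\psi\circ sy)$ with
$\sup_t|\chi_s(t)|_p=O(s^2)$ for each~$p$. So (E1) yields
$\phi\circ\Evol(s\alpha)=sy+O(s^2)$. Consequently,
\[
\frac{d}{ds}\Big|_{s=0}\Evol(\gamma+s\beta)=\Psi(\Evol(\gamma),\beta),
\quad
\Psi(\eta,\beta):=\Big(\int_0^\bullet\Ad(\eta)\beta\Big).\eta\in T_\eta H.
\]
If $f\colon V_\phi\times\cg\to\cg$ is smooth and linear in its second
argument, then $(z,\beta)\mto f\circ(z,\beta)$ is a smooth map
$C([0,1],V_\phi)\times L^1([0,1],\cg)\to L^1([0,1],\cg)$; see \cite{Nik}
and \cite[\S2]{MeR}. Take $f(x,v):=\Ad(\psi(x))v$ and write
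$\eta=\eta_0\,(\psi\circ z)$ near a given $\eta_0\in H$. It follows that
$\Psi$ is smooth. Thus $\Evol$ is $C^1$, with tangent map
$\Psi\circ(\Evol\times\id)$. By induction, $\Evol$ is $C^k$ for all~$k$.
\end{proofof}

\section{Reachable sets}\label{sec-reach}
With Proposition~\ref{cont} at hand, the classical chattering
construction of relaxation theory (see \cite{War}) can be applied.\medskip

\begin{proofof}{Theorem~\ref{thmB}}
By \ref{prim}, $\gamma$ can be approximated in $\cL^1$ by staircase
functions with values in $\overline{\conv}(S)$, and hence by ones with
values in $\conv(S)$. By Proposition~\ref{cont}\,(a), we may assume that
$\gamma$ itself is such a function. Extending it constantly beyond
$[0,T]$ and mollifying, we obtain smooth $\conv(S)$-valued
approximations in~$\cL^1$. This proves the last assertion.

On an interval $J$ of constancy, the value of $\gamma$ is a convex
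combination $\sum_{i=1}^lt_iv_i$ with $v_i\in S$. Divide $J$ into $m$
equal parts, and each part into intervals of relative lengths
$t_1,\ldots,t_l$. Let $\beta_m$ take the values $v_1,\ldots,v_l$ on
these. All $\beta_m$ take their values in one finite subset of~$S$, and
$\int_0^t(\beta_m-\gamma)=O(1/m)$ uniformly in~$t$. So
$\Evol(\beta_m)\to\Evol(\gamma)$, by Proposition~\ref{cont}\,(b).
\end{proofof}

\begin{proofof}{Corollary~\ref{corB}}
Class (a) contains the other two. Since $\{g\in G\colon x_0.g\in U\}$ is
open, the assertion follows from Theorem~\ref{thmB}.
\end{proofof}

\begin{proofof}{Theorem~\ref{thmC}}
Let $\Gamma$ be the set of all $y\colon[0,T]\to\cg$ with $y(0)=0$ and
$y(t)-y(s)\in(t-s)S$ for all $s<t$. By Ascoli's Theorem, $\Gamma$ is
compact in $C([0,T],\cg)$. As $S$ is compact and convex, each measurable
$\gamma\colon[0,T]\to S$ has a primitive in~$\Gamma$. It has an
evolution by case~(A) of Proposition~\ref{exist}, after rescaling time.

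Conversely, let $y\in\Gamma$. Let $\gamma_m\colon[0,T]\to S$ be the
staircase function of difference quotients of $y$ on the $m$th dyadic
partition. Since $S$ is compact and metrizable, countably many
continuous linear functionals $\lambda_j$ separate its points. The
functions $\lambda_j\circ y$ are Lipschitz, so for almost all $t$ all
sequences $(\lambda_j(\gamma_m(t)))_m$ converge. For these~$t$, the
sequence $\gamma_m(t)$ converges in~$S$. The limit defines a Borel
measurable, hence Lusin measurable, function $\gamma\colon[0,T]\to S$.
By dominated convergence, $y$ is a primitive of~$\gamma$.

By Proposition~\ref{cont}\,(b), the map $\Gamma\to C([0,T],G)$,
$y\mto\Evol(\gamma)$ is well defined and continuous. So its image $K$ is
compact. The density assertion follows from Theorem~\ref{thmB} and the
Krein--Milman Theorem. The final assertions follow from the continuity
of $(\eta,t)\mto x_0.\eta(t)$ on the compact set $K\times[0,T]$.
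\end{proofof}

\section{Failure of the bang-bang principle}\label{sec-counter}
The group in Theorem~\ref{thmD} is assembled from finite-dimensional
pieces. On each piece, we find a linear functional which vanishes on
everything obtained from the generators by a few group operations, but
which detects controls with many switches. We then give this functional
a large weight.

\begin{numba}\label{pieces}
For $n\geq2$, let $N_n$ be the complex algebra whose basis consists of
the non-empty words in $x_1,\ldots,x_n$ without repeated letters. The
product of two words is their concatenation if this has no repeated
letter, and $0$ otherwise. Thus $N_n$ is nilpotent. The \emph{support}
of a word is its set of letters. Given $\omega\in\R^n$, let $\omega_w$
be the sum of the $\omega_i$ over the letters $x_i$ of a word~$w$. Then
$\alpha_s(w):=e^{s\omega_w}w$ defines automorphisms of $N_n$ for
$s\in\C$. The Lie group $(1+N_n)\rtimes\C$, with product
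$(g,s)(h,t)=(g\,\alpha_s(h),s+t)$, has the exponential function
\begin{equation}\label{expform}
\exp(a,s)=\Big(1+\sum_{k=1}^nJ_k(s,a),\,s\Big),
\end{equation}
where
\[
J_k(s,a):=\int_{0\leq t_1\leq\cdots\leq t_k\leq1}
\alpha_{st_1}(a)\cdots\alpha_{st_k}(a)\,dt.
\]
For $B\sub N_n$ and $j\geq0$, let $\cO_j(B)$ be the set of all elements
\[
ab,\quad a^k,\quad\alpha_s(a),\quad J_k(s,a)
\qquad(a,b\in B,\;1\leq k\leq n,\;|s|\leq j+1).
\]
\end{numba}

\begin{la}\label{count}
There are integers $d_n\geq0$ with $d_n\to\infty$ and, for each
$n\geq2$, a non-zero polynomial map $\omega\mto\lambda_\omega$ from
$\R^n$ to the dual of $N_n$, with the following properties. Each
$\lambda_\omega$ vanishes on words of length $<n$. For each $\omega$,
there are subspaces $F_0,F_1,\ldots$ of $N_n$ such that
$x_1,\ldots,x_n\in F_0$, $\cO_j(F_d)\sub F_{d+1}$ for all $j$ and~$d$,
and $\lambda_\omega(F_{d_n})=\{0\}$.
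\end{la}
\begin{proof}
Let $a_1,\ldots,a_k\in N_n$, each a linear combination of words with one
fixed support, these supports being disjoint. Then
$\alpha_s(a_i)=e^{s\mu_i}a_i$, with $\mu_i$ linear in~$\omega$. For
$r\geq0$, put
\[
[a_1,\ldots,a_k]_r:=\sum_{\pi\in S_k}
h_r(\sigma_1^\pi,\ldots,\sigma_k^\pi)\,a_{\pi(1)}\cdots a_{\pi(k)},
\qquad\sigma_l^\pi:=\sum_{i\geq l}\mu_{\pi(i)},
\]
where $h_r$ is the sum of all monomials of degree~$r$. This is symmetric
in $a_1,\ldots,a_k$. Substituting $t_l=\tau_1+\cdots+\tau_l$ and
expanding the exponential, we get
\begin{equation}\label{dirichlet}
\int_{0\leq t_1\leq\cdots\leq t_k\leq1}e^{s\sum_lt_l\mu_{\pi(l)}}\,dt
=\sum_{r=0}^\infty\frac{s^r}{(k+r)!}\,
h_r(\sigma_1^\pi,\ldots,\sigma_k^\pi).
\end{equation}
Moreover, $\sum_rh_r(\sigma_1,\ldots,\sigma_k)z^r=\prod_l(1-\sigma_lz)^{-1}$.
Multiply $\sum_r[a_1,\ldots,a_k]_rz^r$ by the product of the
$1-z\sum_{i\in L}\mu_i$ over all non-empty $L\sub\{1,\ldots,k\}$. The
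result is a polynomial of degree $<2^k$. Hence every
$[a_1,\ldots,a_k]_r$ is a linear combination of those with $r<2^k$.

Now define \emph{expressions} recursively. Those of depth $0$ are the
letters. Those of depth $d+1$ are the products $a_1a_2$ and the elements
$[a_1,\ldots,a_k]_r$ with $k\geq1$ and $r<2^k$, where the $a_i$ are
expressions of depth~$d$ with disjoint supports. Each expression has a
support, and it depends polynomially on~$\omega$. Let $F_d$ be the span
of the values at $\omega$ of the expressions of depth~$d$. Since
$[a]_0=a$, we have $F_d\sub F_{d+1}$. Clearly $\alpha_s(F_d)=F_d$ and
$F_dF_d\sub F_{d+1}$. Expanding $a^k$ and $J_k(s,a)$ multilinearly and
using (\ref{dirichlet}), we see that both lie in $F_{d+1}$ if
$a\in F_d$.

Let $e_d(m)$ be the number of formal expressions of depth $d$ with a
given support of size~$m$, the arguments of $[\cdots]_r$ being
unordered. This number does not depend on $n\geq m$. The series
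$\Phi_d(z):=\sum_me_d(m)z^m/m!$ satisfy
\[
\Phi_0(z)=z,\qquad\Phi_{d+1}=\Phi_d^2+e^{2\Phi_d}-1.
\]
So each $\Phi_d$ is entire, whence $e_d(n)/n!\to0$ as $n\to\infty$. Let
$d_n$ be the largest $d\leq n$ with $e_d(n)<n!$. It exists as
$e_0(n)=0$, and $d_n\to\infty$.

There are $n!$ words of length~$n$. The requirement that a functional on
their span annihilate all expressions of depth $d_n$ with full support
is a system of fewer than $n!$ linear equations. It has a non-zero
solution over the field $\R(\omega_1,\ldots,\omega_n)$. Clearing
denominators gives~$\lambda_\omega$.
\end{proof}

\begin{la}\label{norms}
For all $n\geq2$, $\omega\in\R^n$ and $R>0$, there are norms
$\|\cdot\|_0\leq\|\cdot\|_1\leq\cdots$ on $N_n$ such that:
\begin{itemize}
\item[\rm(a)] $\|x_i\|_j\leq1$ for all $i$ and all $j\leq d_n$;
\item[\rm(b)] $\|a\|_0\geq R\,|\lambda_\omega(a)|$ for all $a\in N_n$;
\item[\rm(c)] for all $a,b\in N_n$, $j\geq0$, $k\geq1$ and $|s|\leq j+1$,
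\begin{align*}
\|ab\|_j&\leq\|a\|_{j+1}\|b\|_{j+1},&
\|\alpha_s(a)\|_j&\leq\|a\|_{j+1},\\
\|a^k\|_j&\leq\|a\|_{j+1}^k,&
\|J_k(s,a)\|_j&\leq\|a\|_{j+1}^k.
\end{align*}
\end{itemize}
\end{la}
\begin{proof}
Put $d:=d_n$. For $\ve\geq0$, let $B_d(\ve)$ be the sum of the
absolutely convex hull of $\{x_1,\ldots,x_n\}$ and the closed Euclidean
$\ve$-ball. For $j=d-1,\ldots,0$, let $B_j(\ve)$ be the absolutely
convex hull of $\cO_j(B_{j+1}(\ve))$. These sets are compact and depend
continuously on $\ve$ in the Hausdorff metric. Since $B_0(0)\sub F_d$,
we can fix $\ve>0$ such that $|\lambda_\omega|\leq1/R$ on $B_0(\ve)$.
Write $B_j:=B_j(\ve)$ for $j\leq d$. For $j\geq d$, choose recursively a
closed Euclidean ball $B_{j+1}$ around~$0$ so small that
$\cO_j(B_{j+1})\sub B_j$. The Minkowski functionals of the $B_j$ have
the required properties, by homogeneity.
\end{proof}

For $u\in L^1([0,1],\R)$ and $\omega\in\R^n$, let
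$g_{u,\omega}\in1+N_n$ be the value at $t=1$ of the solution to
\begin{equation}\label{ode}
g'(t)=u(t)\,g(t)\,\alpha_t(x_1+\cdots+x_n),\qquad g(0)=1.
\end{equation}
It depends continuously on~$u$. We put $\lambda_\omega(1):=0$. Let
$\Sigma_n\sub L^1([0,1],\R)$ be the compact set of staircase functions
with values in $\{-1,1\}$ and at most $n-2$ changes of sign; thus
$\Sigma_1=\emptyset$.

\begin{la}\label{detect}
If $u\in\Sigma_n\setminus\Sigma_{n-1}$, then
$\lambda_\omega(g_{u,\omega})\neq0$ for some $\omega\in\,]0,1[^n$.
\end{la}
\begin{proof}
Extended by $0$, the function $u$ has exactly $n$ jumps, at points
$0=\tau_1<\cdots<\tau_n=1$. Let $u_k$ be its value on
$]\tau_k,\tau_{k+1}[$, and $u_0:=u_n:=0$. For $v\in\R$ and
$\omega\in\,]0,1[^n$, define
\[
E_v:=1+\sum_{w=x_{i_1}\cdots x_{i_l}}
\frac{v^l\,w}{\omega_{i_1}(\omega_{i_1}+\omega_{i_2})\cdots
(\omega_{i_1}+\cdots+\omega_{i_l})},
\]
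the sum being over all basis words. Comparing coefficients, we see that
$t\mto\alpha_t(E_v)$ solves the differential equation in (\ref{ode}) for
the constant control~$v$. Therefore
\[
g_{u,\omega}=\prod_{k=1}^{n-1}
\alpha_{\tau_k}(E_{u_k})^{-1}\alpha_{\tau_{k+1}}(E_{u_k})
=\prod_{k=1}^n\alpha_{\tau_k}(H_k),
\qquad H_k:=E_{u_{k-1}}E_{u_k}^{-1}.
\]
The coefficients of $H_k$ are rational in~$\omega$. Its constant term
is~$1$, and the coefficient of $x_i$ is $(u_{k-1}-u_k)/\omega_i\neq0$.
Expand the product, and sort the terms of length $n$ by the factor
$\kappa(i)$ which supplies the letter~$x_i$. We obtain
\[
\lambda_\omega(g_{u,\omega})=
\sum_{\kappa\colon\{1,\ldots,n\}\to\{1,\ldots,n\}}
r_\kappa(\omega)\,e^{\omega_1\tau_{\kappa(1)}+\cdots+\omega_n\tau_{\kappa(n)}}
\]
with rational functions $r_\kappa$. If $\kappa$ is bijective, then
\[
r_\kappa(\omega)=\frac{\prod_k(u_{k-1}-u_k)}{\omega_1\cdots\omega_n}\,
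\lambda_\omega(x_{\kappa^{-1}(1)}\cdots x_{\kappa^{-1}(n)}).
\]
As $\omega\mto\lambda_\omega$ is non-zero, one of these $r_\kappa$ is
non-zero. The exponents are pairwise distinct linear forms in~$\omega$,
so the exponentials are linearly independent over the rational
functions. Hence the sum does not vanish identically on $]0,1[^n$.
\end{proof}

\begin{proofof}{Theorem~\ref{thmD}}
A \emph{test of order $n$} is a pair $(\omega,R)$ with
$\omega\in\,]0,1[^n$ and $R>0$. It \emph{detects} $u$ if
$R\,|\lambda_\omega(g_{u,\omega})|>1$, which is an open condition
on~$u$. Suppose that finitely many tests of order $<n$ have been chosen
which together detect all of $\Sigma_{n-1}$. The elements of $\Sigma_n$
they miss form a compact subset of $\Sigma_n\setminus\Sigma_{n-1}$. By
Lemma~\ref{detect}, finitely many tests of order $n$ detect these; we
always choose at least one. In this way we get tests
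$(\omega^\nu,R_\nu)$ of orders $n_\nu\to\infty$ ($\nu\in\N$), such that
every staircase function $[0,1]\to\{-1,1\}$ is detected by one of them.

Put $c_\nu:=1/(\nu n_\nu)$. Let $A_\nu:=N_{n_\nu}$, with the
automorphisms defined by~$\omega^\nu$ and the norms from
Lemma~\ref{norms} for $R:=R_\nu c_\nu^{-n_\nu}$. Define
\[
A:=\Big\{a\in\prod_\nu A_\nu\colon
\lim_{\nu\to\infty}\|a_\nu\|_j=0\mbox{ for all $j$}\Big\},\qquad
\|a\|_j:=\sup_\nu\|a_\nu\|_j.
\]
This is a complex Fr\'echet space. Componentwise multiplication is
continuous, by Lemma~\ref{norms}\,(c).

Let $f_\nu\colon A_\nu\times\C\to A_\nu$ be entire maps such that
\begin{equation}\label{holo}
\|f_\nu(a,s)\|_j\leq2\|a\|_{j+1}\quad
\mbox{whenever $\|a\|_{j+1}\leq\frac12$ and $|s|\leq j+1$.}
\end{equation}
We claim that $f(a,s):=(f_\nu(a_\nu,s))_\nu$ defines a smooth map
$A\times\C\to A$. Indeed, fix $(a,s)$ and $j>|s|$. On the neighbourhood
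of all $(b,z)$ with $\|b-a\|_{j+1}<\frac14$ and $|z|<j+1$, the estimate
(\ref{holo}) applies to all $\nu$ outside a fixed finite set. So $f$
takes values in~$A$ and is locally bounded with respect to each norm. On
complex lines, $f$ is the locally uniform limit of its finite
truncations, and thus holomorphic. Such a map is complex analytic (see
\cite{BS}) and hence smooth.

By Lemma~\ref{norms}\,(c), the maps $\alpha_s(a)$,
$(1+a)^{-1}-1=\sum_{k\geq1}(-a)^k$ and $\sum_{k\geq1}J_k(s,a)$
satisfy~(\ref{holo}). Consequently,
\[
G:=(1+A)\rtimes\C
\]
is a Fr\'echet-Lie group, which we regard as a real Lie group. Formula
(\ref{expform}), read componentwise, defines a smooth exponential
function for~$G$.

Let $\xi_\nu:=c_\nu(x_1+\cdots+x_{n_\nu})$. Then
$\|\xi_\nu\|_j\leq1/\nu$ as soon as $d_{n_\nu}\geq j$, so $\xi\in A$. Put
\[
X:=(\xi,1),\qquad Y:=(-\xi,1),\qquad
U:=\{(1+a,s)\in G\colon\|a\|_0<1\}.
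\]
Then $U$ is a neighbourhood of $\exp(\frac12(X+Y))=(1,1)$. A staircase
function $\beta\colon[0,1]\to\{X,Y\}$ has the form $(u\xi,1)$ with $u$
taking the values $\pm1$. Write $\evol(\beta)=(1+a,1)$, and let the
$\nu$th test detect~$u$. The component $1+a_\nu$ is the value at $t=1$
of the solution to (\ref{ode}) with $c_\nu u$ in place of~$u$. Its part
of length $n_\nu$ is therefore $c_\nu^{n_\nu}$ times that of
$g_{u,\omega^\nu}$. By Lemma~\ref{norms}\,(b),
\[
\|a\|_0\geq R_\nu c_\nu^{-n_\nu}|\lambda_{\omega^\nu}(a_\nu)|
=R_\nu|\lambda_{\omega^\nu}(g_{u,\omega^\nu})|>1.
\]
So $\evol(\beta)\notin U$. This applies to the Trotter products
$(\exp(\frac{X}{2m})\exp(\frac{Y}{2m}))^m$, which hence do not converge
to $\exp(\frac12(X+Y))$. By Theorem~\ref{thmB}, $G$ is not regular.
\end{proofof}

\begin{rem}
Already the Fr\'echet-Lie group $1+A$ is not regular. To see this, let
$u_m$ alternate between $1$ and $-1$ on intervals of length $1/(2m)$.
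The controls $t\mto u_m(t)\alpha_t(\xi)$ are uniformly bounded, and their
primitives tend to $0$ uniformly. If $1+A$ were regular, the endpoints
$1+a$ of their evolutions would tend to~$1$, by
Proposition~\ref{cont}\,(b). But $\|a\|_0>1$ for each of them.
\end{rem}

\end{document}
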